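# Landau damping for every bounded interaction symbol, with critical regularity in velocity only

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove nonlinear Landau damping on the torus for every interaction potential with bounded Fourier coefficients. This includes potentials more singular than Coulomb, up to the Dirac potential (the Vlasov–Benney equation). If $|\hat W(k)|\lesssim|k|^{-1-\gamma}$ with $\gamma\ge-1$, a perturbation of size $\epsilon$ needs finitely many derivatives in $x$, and Gevrey regularity in $v$ with the critical exponent $s=1/(2+\gamma)$ and radius $C\epsilon^s$. A lower bound shows that this exponent and this order of the radius are optimal for Lipschitz stability.

## 1. Introduction

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge1$, with normalized measure. We consider

$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla W*\rho,\qquad \rho=\int(f-\mu)\,dv,\tag{1}$$

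with real data $f(0)=\mu(v)+h(x,v)$. The profile is $g(t,x,v)=f(t,x+tv,v)-\mu(v)$. We write $z=(k,\eta)\in\mathbb Z^d\times\mathbb R^d$ and $\hat g(z)=\iint e^{-ik\cdot x-i\eta\cdot v}g\,dx\,dv$, so that $\hat\rho(t,k)=\hat g(t,k,kt)$.

### 1.1 Known results

Suppose that $|\hat W(k)|\lesssim|k|^{-1-\gamma}$ and that $\mu$ is linearly stable. The Coulomb case is $\gamma=1$.

- Mouhot and Villani [MV] proved damping for $\gamma\ge1$ and data analytic in $(x,v)$.
- Bedrossian, Masmoudi and Mouhot [BMM] allowed the weight $e^{\lambda\langle k,\eta\rangle^s}$ with $s>1/(2+\gamma)$, still for $\gamma\ge1$. See also [GNR].
- Ionescu, Pausader, Wang and Widmayer [IPWW] reached $s=1/3$ for the Coulomb interaction, with fixed radius $\lambda$ and Gevrey regularity in both variables. This is the best previous damping theorem for Vlasov–Poisson on the torus.
- Faou and Rousset [FR] treated Sobolev data when $W$ is a trigonometric polynomial.
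- Zillinger [Z2] allowed a radius shrinking with $\epsilon$, for $\mu=0$ and finite times.
- Echo instabilities were constructed by Bedrossian [B] and Zillinger [Z1]. Luo [L] recently obtained divergence of a Sobolev norm of the profile for Vlasov–Poisson data of size $O(\epsilon)$ and Gevrey-3 radius $\epsilon^{1/3}$. That paper points to a large multiple of $\epsilon^{1/3}$ as the stable regime.

I know of no nonlinear damping theorem on the torus for $\gamma<1$. For Vlasov–Benney ($\gamma=-1$), the results [JN, HR] are local in time.

### 1.2 Results

Let $w:[0,\infty)\to[0,1]$ be continuous and nonincreasing, with $w(0)=1$. Define

$$\Phi(r)=\int_0^\infty\log_+\frac{r\,w(q)}{q}\,dq\ \le\ r .$$

Fix $\sigma\ge2d+23$, $\lambda\ge0$ and $0<s\le1$. Put $M=\lfloor d/2\rfloor+1$. For a function $u(x,v)$, write $\mathbf u=(\partial_\eta^\alpha\hat u)_{|\alpha|\le M}$. With $\|\cdot\|$ the norm of $L^2(\mathbb Z^d\times\mathbb R^d)$, set

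$$\|u\|_{X_\delta}=\big\|\langle z\rangle^\sigma e^{\lambda|\eta|^s+8\Phi(\delta|\eta|)}\,\mathbf u\big\| .$$

This norm involves only $\sigma$ derivatives in $x$, and $\lambda=0$ is allowed. We make three assumptions.

**(H1)** $\hat W$ is real and even, and $|\hat W(k)|\le C_0w(|k|)$ for $k\ne0$.

**(H2)** $\mu\in L^1(\mathbb R^d)$ and $\|\nabla_v\mu\|_{X_{\delta_1}}\le C_0$ for some $\delta_1>0$.

**(H3)** (Penrose condition.) Let $K_k(r)=\hat W(k)\,r\,\hat\mu(rk/|k|)$. Let $\lambda_*=\lambda$ if $s=1$, and $\lambda_*=0$ if $s<1$. For some $\kappa>0$,

$$\Big|1+\int_0^\infty e^{-\omega r}K_k(r)\,dr\Big|\ge\kappa\qquad(k\ne0,\ \operatorname{Re}\omega\ge-\lambda_*).$$

**Theorem 1.** *Assume (H1)–(H3). Let $0<\theta\le\frac12$, $\lambda'=(1-\theta)^s\lambda$ and $m=\sigma-d-11$. There are $\delta_0,c_*,C>0$, depending only on $d,\sigma,\lambda,s,\theta,C_0,\delta_1,\kappa$, with the following property. If*

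$$0<\delta\le\delta_0,\qquad \|h\|_{X_\delta}\le\epsilon\le c_*\delta,$$

*then (1) has a global classical solution, unique in the class specified in §5. There is a function $g_\infty$ such that, for $t\ge0$ and $k\neq0$,*

$$|\hat\rho(t,k)|\le C\epsilon\,\big((1+t)|k|\big)^{-m}e^{-\lambda'|kt|^s},\tag{2}$$

$$\|\langle z\rangle^m(\mathbf g(t)-\mathbf g_\infty)\|\le C\epsilon(1+t)^{-1/2}e^{-\lambda't^s},\qquad|\hat g_\infty(0,\eta)|\le C\epsilon e^{-\lambda'|\eta|^s}.\tag{3}$$

*Two such solutions satisfy*

$$\sum_{k\ne0}\int_0^\infty|k|\,|\hat\rho_1-\hat\rho_2|^2(t,k)\,dt\le C\|h_1-h_2\|_{X_\delta}^2.\tag{4}$$

Negative times follow by the symmetry $v\mapsto-v$. The choice $w\equiv1$, $s=1$ gives the exponential damping of [MV] for every bounded $\hat W$, without analyticity in $x$. If $w$ decays exponentially, then $\Phi(r)\lesssim\log^2(2+r)$, far below every Gevrey class. If $w$ has compact support and $\lambda=0$, Sobolev regularity suffices, as in [FR].

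**Corollary 2.** *Let $\hat W$ be real and even, with $|\hat W(k)|\le C_0|k|^{-1-\gamma}$ and $\gamma\ge-1$. Put*

$$s=\frac1{2+\gamma},\qquad\|u\|_{\mathcal G_\lambda}=\|\langle z\rangle^\sigma e^{\lambda|\eta|^s}\mathbf u\|.$$

*Assume that $\mu\in L^1$, that $\nabla\mu\in\mathcal G_{\lambda_0}$ for some $\lambda_0>0$, and that (H3) holds with $\lambda_*=0$.*

*(a) There are $C_1,\epsilon_0>0$ such that (2)–(3) hold with $\lambda'=0$ whenever $\epsilon\le\epsilon_0$ and*

$$\big\|\langle z\rangle^\sigma e^{C_1(\epsilon|\eta|)^s}\mathbf h\big\|\le\epsilon .$$

*(b) For each $0<\lambda'<\lambda_0$, (2)–(3) hold whenever $\epsilon=\|h\|_{\mathcal G_{\lambda_0}}$ is small enough. If $\gamma=-1$, we require here (H3) with $\lambda_*=\lambda_0$.*

Three things are new: the range $-1\le\gamma<1$ together with the endpoint exponent for every $\gamma$, the finite regularity in $x$, and global stability at radius $C_1\epsilon^s$. The last two improve [IPWW] for Vlasov–Poisson itself.

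**Corollary 3 (quasineutral limit for all times).** *Let $\hat W_\varepsilon(k)=(1+\varepsilon^2|k|^2)^{-1}$ for $0\le\varepsilon\le1$. Assume (H2) with $w\equiv1$, and (H3) uniformly in $\varepsilon$. For fixed $h$ as in Theorem 1, the corresponding profiles satisfy*

$$\sup_{t\ge0}\|g^\varepsilon(t)-g^0(t)\|_{H^{m-1}}\to0\qquad\text{as }\varepsilon\to0.$$

For the lower bound, fix $\phi\in C_c^\infty((0,1))$ with $\phi\ge0$ and $\int\phi=1$. Fix a real even $\chi\in C_c^\infty(\mathbb R^{d-1})$ with $\chi(0)=1$. Let $h_{j,r}$ be the real function whose only spatial modes are $\pm je_1$, with

$$\hat h_{j,r}(je_1,\eta)=\phi(\eta_1-r)\chi(\eta_2,\dots,\eta_d).$$

**Theorem 4.** *Assume (H1)–(H3). There are $c,\epsilon_0>0$ such that the following holds for $0<\epsilon\le\epsilon_0$, $r_0\ge1$ and integers $j_0\ge1$. The density $\rho^a$ of the solution with data $h=\epsilon h_{-1,0}+ah_{j_0,r_0}$ satisfies*

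$$\liminf_{a\downarrow0}\frac{\|\hat\rho^a(\cdot,e_1)-\hat\rho^0(\cdot,e_1)\|_{L^2(0,\infty)}}a\ge\frac c{\sqrt{j_0+1}}\prod_{j=2}^{j_0}\frac{c\,\epsilon r_0|\hat W(je_1)|}{j}.$$

*If $|\hat W(je_1)|\ge c_1w(j)$ for all $j\ge1$, then for a suitable $j_0\le\max(1,cc_1\epsilon r_0)$ the right side is $\gtrsim\langle\epsilon r_0\rangle^{-3}e^{\Phi(cc_1\epsilon r_0)}$.*

So the weight in (4) is optimal up to the constants in $8\Phi(\delta|\eta|)$ and polynomial factors. When $|\hat W(k)|\approx|k|^{-1-\gamma}$, estimate (4) fails for Gevrey exponents below $s=1/(2+\gamma)$. It also fails at the exponent $s$ if the radius is a small multiple of $\epsilon^s$.

Theorem 4 concerns Lipschitz stability; it does not say that the field fails to decay. I have not optimized $\sigma$, and I do not treat the wave operators of [IPWW]. As in [IPWW], $\nabla\mu$ is required to have $M$ velocity moments in $L^2$.

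### 1.3 Method and credit

The function $e^{\Phi}$ is a continuous version of the heuristic echo product of [MV]. The split into transport and reaction terms, the pair of high and low norms, and the Schur test come from [BMM]. Time-dependent weights adapted to echoes appear in [BM, B, IPWW]. The field-free background in Theorem 4 is the one used in [Z1].

The proof rests on three weights.

- An explicit subadditive weight $\Lambda$ pays for each echo.
- A function $N$ switches that weight off in the frequency region reached by spatial roughness.
- A weight $J$ gains one velocity derivative on frequencies that have yet to contribute to the density. This removes the derivative loss for singular $W$.

The last two use the classical positive commutator method; compare [JLT].

Below, $\delta\le\min(\delta_1,\frac12)$. Implicit constants depend only on the parameters listed in Theorem 1, and never on $\delta$ or $w$.

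## 2. The weights

For $t\ge0$ and $\ell\in\mathbb Z^d\setminus\{0\}$ put

$$T=1+t,\qquad L=T|\ell|,\qquad\xi=\eta-kt,\qquad z'=(k',\eta')=(k-\ell,\eta-\ell t).$$

A prime on a function of $z$ means evaluation at $z'$. We use repeatedly that

$$\xi'=\xi,\qquad\langle\xi\rangle\le T\langle z'\rangle,\qquad|z-z'|\le L,\qquad T\le L.$$

### 2.1 The echo weight

With $r/(2t)=\infty$ at $t=0$, define

$$\Lambda(t,r)=\lambda r^s+8\int_0^{r/(2t)}\log_+\frac{\delta r\,w(q)}q\,dq,\qquad b(t)=1-\frac{\theta t}T\in[1-\theta,1].$$

Thus $\Lambda(0,r)=\lambda r^s+8\Phi(\delta r)$.

**Lemma 5.** *The function $\Lambda$ is nonincreasing in $t$, and nondecreasing and subadditive in $r$. There is $p(t,r)>0$, with $p$ nondecreasing and $p/r$ nonincreasing in $r>0$, such that $p\le r\partial_r\Lambda\le Tp$.*

*Proof.* Monotonicity is clear. The substitution $q=ry$ gives

$$\frac{\Lambda}{r}=\lambda r^{s-1}+8\int_0^{1/(2t)}\log_+\frac{\delta w(ry)}y\,dy.$$

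This is nonincreasing in $r$, which implies subadditivity.

Let $q_*(r)>0$ be the unique solution of $q=\delta rw(q)$. Then $q_*$ is nondecreasing and $q_*/r=\delta w(q_*)$ is nonincreasing. The integrand defining $\Lambda$ is positive exactly for $q<q_*$. Hence

$$r\partial_r\Lambda=p+8\,\frac r{2t}\log_+\!\Big(2\delta t\,w\big(\tfrac r{2t}\big)\Big),\qquad p:=s\lambda r^s+8\min\Big(\frac r{2t},q_*\Big).$$

The logarithm is at most $t$, and it vanishes unless $r/(2t)<q_*$. ∎

**Lemma 6 (echo bound).** *Let $k,\ell\ne0$ and $0<\tau<t$. Put $r=b(t)|k|t$, $\Delta=\Lambda(\tau,r)-\Lambda(t,r)\ge0$ and $z'=(k-\ell,kt-\ell\tau)$. Then*

$$w(|\ell|)\,|k|(t-\tau)\,e^{-\Delta}\le\delta^{-1}\langle z'\rangle^2 .$$

*Proof.* We have $k(t-\tau)=\eta'-k'\tau$. If $k'=0$ or $\tau\le2|\eta'|$, then $|k|(t-\tau)\le2\langle z'\rangle^2$, which suffices.

Otherwise

$$\tau/2\le|k|(t-\tau)\le2|k'|\tau,\qquad|k|t\le(|\ell|+\tfrac12)\tau.$$

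The interval $[r/(2t),r/(2\tau)]$ then has length $b(t)|k|(t-\tau)/(2\tau)\ge\frac18$. On it, $q\le|\ell|$ and $r/q\ge2\tau$. Therefore $\Delta\ge\log_+(2\delta\tau w(|\ell|))$, and the left side is at most $|k'|/\delta$. ∎

### 2.2 The phase-space weights

Define

$$N=b(t)|\eta|-\frac{\theta t}{T^2}|\xi|,\qquad Q=T^{-1/2}\big(|\eta+k|-T|k|\big).$$

We have $t\,\partial_t|\xi|=(\xi-\eta)\cdot\xi/|\xi|\ge|\xi|-|\eta|$ and $\xi=(\eta+k)-Tk$. It follows that, almost everywhere,

$$\partial_tN\le-\frac{2\theta}{T^3}|\xi|,\qquad\partial_tQ=-\frac{|\eta+k|+T|k|}{2T^{3/2}}\le-\frac{|\xi|+|k|}{4T^{3/2}}.\tag{5}$$

Also

$$|N-N'|\le b(t)t|\ell|,\qquad|Q-Q'|\le2L,\qquad|Q|\le|\xi|,\qquad Q\le|\eta+k|.\tag{6}$$

Let $\nu(y)=\frac12(y+\sqrt{y^2+4})$. This function is increasing and 1-Lipschitz, with $y_+\le\nu\le y_++1$ and $d\nu/dy=\nu/\sqrt{y^2+4}$. Since $\nu(y)\approx\langle y\rangle^{\pm1}$ for $\pm y\ge0$,

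$$\nu(y_1)\lesssim\langle y_1-y_2\rangle^2\nu(y_2).\tag{7}$$

For $n\in\{0,\sigma-3\}$ set

$$H=e^{\Lambda(t,\nu(N))},\qquad J=1+\nu(Q),\qquad A=\langle z\rangle^nHJ,\qquad\Gamma=-\partial_t\log A,$$

$$P=P(t,\ell)=e^{\Lambda(t,\,b(t)t|\ell|)},\qquad[u(t)]_j=\|\langle z\rangle^jH(t)\mathbf u(t)\|.$$

**Lemma 7.**

*(i) $N$ and $H$ are nonincreasing in $t$, and*

$$H\lesssim e^{\Lambda(0,|\eta|)},\quad P(t,\ell)\le H(t,\ell,\ell t),\quad H\le PH',\quad1\le J\lesssim\min(\langle\xi\rangle,\langle z\rangle).$$

*(ii) $\Gamma\gtrsim T^{-3}|k|\langle\xi\rangle^{-2}$.*

*(iii) If $L\le\langle z'\rangle$ or $n=0$, then*

$$A\lesssim LPA',\qquad|\xi|\,|A-A'|\lesssim L^9P\big(1+\sqrt{\Gamma\Gamma'}\big)A'.$$

*(iv) If $L>\langle z'\rangle$ or $n=0$, then $A+A'\lesssim L^nP\langle\xi\rangle H'$.*

*(v) For $0\le j\le\sigma$ we have $H|\hat u|\lesssim\langle z\rangle^{-j}[u]_j$. For all $k_0\in\mathbb Z^d$, $\eta_0\in\mathbb R^d$ and $k\ne0$,*

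$$\int_{\mathbb R}|k|\,|A\hat u|^2(\tau,k_0,\eta_0+kt)\,dt\lesssim\int|A\mathbf u|^2(\tau,k_0,\eta)\,d\eta.$$

*Proof.* Part (i) follows from Lemma 5, (5), (6) and $N(0,z)=|\eta|$. Part (iv) follows from (i).

The weights change by bounded factors when $\eta$ moves by at most 1. Since $M>d/2$, Sobolev's inequality on unit balls in $\eta$ gives the first claim of (v). Integrating the same local inequality along a line gives the second.

For (ii) and (iii), let

$$a_1(y)=\frac{p(t,\nu(y))}{\sqrt{y^2+4}},\qquad a_2(y)=\frac{\nu(y)}{(1+\nu(y))\sqrt{y^2+4}},\qquad a=a_1(N)+a_2(Q).$$

Then

$$a_1\le\partial_y\big[\Lambda(t,\nu(y))\big]\le Ta_1,\qquad a_2=\partial_y\log(1+\nu)\gtrsim\langle y\rangle^{-2}.$$

By (5) and $|Q|\le|\xi|$,

$$\Gamma\gtrsim T^{-3}\big(|\xi|a+|k|\langle\xi\rangle^{-2}\big).\tag{8}$$

This proves (ii).

Both $p(t,r)$ and $r/(1+r)$ are nondecreasing in $r$, and become nonincreasing after division by $r$. So (7) gives $a_i(y_1)\lesssim\langle y_1-y_2\rangle^3a_i(y_2)$. Put $V=HJ$. The mean value theorem and (6) yield

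$$|\log V-\log V'|\lesssim L^5\min(a,a').$$

Moreover $J\le(1+2L)J'$, so $V\lesssim LPV'$. Using (8) at $z$ and at $z'$, we obtain

$$|\xi|\,|V-V'|\lesssim L^6P\,|\xi|\sqrt{aa'}\,V'\lesssim L^9P\sqrt{\Gamma\Gamma'}\,V'.$$

This proves (iii) for $n=0$. If $L\le\langle z'\rangle$, we also have $\langle z\rangle\le2\langle z'\rangle$ and

$$|\xi|\,\big|\langle z\rangle^n-\langle z'\rangle^n\big|\lesssim L^2\langle z'\rangle^n.$$

This proves the remaining case. ∎

## 3. The linear response

Convolutions in $r$ are taken on $[0,\infty)$. Let $G_k$ be the resolvent kernel, defined by $G_k+K_k*G_k=K_k$. The solution of $\varphi+K_k*\varphi=S$ is $\varphi=S-G_k*S$.

**Lemma 8.** *There is $\delta_0>0$ such that, uniformly in $k\ne0$ and $\delta\le\delta_0$,*

$$\int_0^\infty(1+r)^{\sigma-3}e^{\Lambda(0,r)}|G_k(r)|\,dr\lesssim1 .$$

*Proof.* By (H2) and Sobolev's inequality, $|K_k(r)|\lesssim(1+r)^{-\sigma}e^{-\Lambda(0,r)}$. Put $K=e^{\lambda_*r}K_k$ and $G=e^{\lambda_*r}G_k$, so that $G+K*G=K$.

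By (H3) and the Paley–Wiener theorem, $\varphi\mapsto\varphi+K*\varphi$ has a causal inverse on $L^2(0,\infty)$ of norm at most $1/\kappa$. Hence, for every $r_1>0$,

$$\kappa\|\varphi\|_{L^2(0,r_1)}\le\|\varphi+K*\varphi\|_{L^2(0,r_1)}.\tag{9}$$

Set

$$\psi(r)=\lambda r^s-\lambda_*r+(\sigma-2)\log(1+r),\qquad\Omega(r)=\exp\big(\min(\delta_0r,\psi(r))+8\Phi(\delta r)\big).$$

The function $\psi$ is concave, nondecreasing and $o(r)$, with $\psi(0)=0$. So $\Omega$ is nondecreasing and submultiplicative. Also $|K|\Omega\lesssim(1+r)^{-2}$ and $\log\Omega\le9\delta_0r$. We can therefore fix $\delta_0\le\min(\delta_1,\frac12)$ so small that

$$\int|K|(\Omega-1)\,dr\le C\int(1+r)^{-2}\min(1,9\delta_0r)\,dr\le\frac\kappa2.$$

Now

$$\Omega G+K*(\Omega G)=\Omega K-\int_0^rK(r-y)\big(\Omega(r)-\Omega(y)\big)G(y)\,dy,$$

and $0\le\Omega(r)-\Omega(y)\le\Omega(y)(\Omega(r-y)-1)$. By (9) and Young's inequality,

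$$\|\Omega G\|_{L^2}\le\frac2\kappa\|\Omega K\|_{L^2}\lesssim1.$$

Finally $\min(\delta_0r,\psi)\ge\psi-C$, and Cauchy–Schwarz completes the proof. ∎

## 4. The a priori estimate

We regularize the equation with a parameter $1\le R\le\infty$. Let $\varphi_R(\xi)=\xi/\langle\xi/R\rangle$, with $\varphi_\infty(\xi)=\xi$. Then $|\varphi_R|\le|\xi|$, and its derivatives of orders $1,\dots,M$ are bounded uniformly in $R$. Define

$$\hat E[u](t,\ell)=-i\ell\,\hat W(\ell)\,1_{0<|\ell|\le R}\,\hat u(t,\ell,\ell t),$$

$$\widehat{\mathcal Lu}(z)=-\hat E[u](t,k)\cdot\widehat{\nabla\mu}(\xi),\qquad\widehat{\mathcal B(u_1,u_2)}(z)=-i\sum_{\ell\ne0}\hat E[u_1](t,\ell)\cdot\varphi_R(\xi)\,\hat u_2(z').$$

For $R=\infty$, equation (1) is equivalent to

$$\partial_tg=\mathcal Lg+\mathcal B(g,g).\tag{10}$$

We treat two cases together, for real solutions on an interval $[0,t_*]$.

- **Case A.** Here $R<\infty$, $n=\sigma-3$, and $u=g=\tilde g\in C^1([0,t_*];X_\delta)$ solves (10). A term in the sum $\mathcal B(g,g)$ is called *transport* if $L\le\langle z'\rangle$, and *reaction* otherwise.
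- **Case B.** Here $R=\infty$, $n=0$, both $g$ and $\tilde g$ solve (10), and $u=\tilde g-g$. Thus $\partial_tu=\mathcal Lu+\mathcal B(g,u)+\mathcal B(u,\tilde g)$. All terms of $\mathcal B(g,u)$ are transport, and all terms of $\mathcal B(u,\tilde g)$ are reaction.

In both cases a transport term pairs $E[g]$ with $u$ and obeys Lemma 7(iii). A reaction term pairs $E[u]$ with $\tilde g$ and obeys Lemma 7(iv). Put

$$\varrho(t,\ell)=\hat u(t,\ell,\ell t),\qquad F_\ell=|\ell|^{1/2}L^nP\,|\varrho(t,\ell)|,\qquad F^2=\sum_{\ell\ne0}F_\ell^2,$$

$$Y^2=\|\varrho\|_Y^2=\int_0^{t_*}F^2\,dt,\qquad U=A|\mathbf u|,\qquad\epsilon_u=\|u(0)\|_{X_\delta}.$$

**Proposition 9.** *There is $c_0\in(0,1)$ with the following property. Let $\delta\le\delta_0$, and suppose that*

$$[g(t)]_{d+11},\ [\tilde g(t)]_{d+11}\le\beta:=c_0\delta\qquad\text{on }[0,t_*].$$

*Then $Y\lesssim\epsilon_u$ and $\|U(t)\|\lesssim\epsilon_uT^6$, uniformly in $R$ and $t_*$.*

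*Proof.* The local Sobolev inequality gives $F\lesssim[u]_{n+1}$, so $Y<\infty$. By Lemma 7(i), (v) and (H1),

$$\sum_\ell L^9P|\hat E[g]|\lesssim\beta\sum_\ell L^{-d-1}\lesssim\beta T^{-2},\qquad L^nP|\hat E[u]|\lesssim w(|\ell|)\,|\ell|^{1/2}F_\ell.\tag{11}$$

**Step 1: energy.** Both $A\mathbf u$ and $A\partial_t\mathbf u$ are bounded in $L^2$ on $[0,t_*]$. In Case A this holds because $u\in C^1X_\delta$. In Case B it follows from (10), the hypothesis, and $A\langle\xi\rangle\lesssim L^2P\langle z'\rangle^2H'$.

We may thus integrate $\partial_t(A^2|\mathbf u|^2)$ first in $t$ and then in $z$. With $D=\|\Gamma^{1/2}U\|$, this shows that $D\in L^2_t$ and

$$\tfrac12\tfrac d{dt}\|U\|^2+D^2=\operatorname{Re}\int A^2\,\partial_t\mathbf u\cdot\bar{\mathbf u}\,dz.$$

Since $E[g]$ is real and $\xi'=\xi$, the exchange $(z,\ell)\leftrightarrow(z',-\ell)$ shows that

$$\operatorname{Re}\sum_\ell\int i\hat E[g](\ell)\cdot\varphi_R(\xi)\,A'\mathbf u'\cdot A\bar{\mathbf u}\,dz=0.$$

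By this identity and the Leibniz rule in $\eta$, the contribution of $\mathcal B(g,u)$ is at most

$$C\sum_\ell\int|\hat E[g](\ell)|\,\big(|\xi||A-A'|+A\big)\,|\mathbf u'|\,U\,dz.$$

By Lemma 7(iii), Cauchy–Schwarz and (11), the transport part of this expression is $\lesssim\beta T^{-2}(\|U\|^2+D^2)$.

By Lemma 7(iv) and (11), the reaction terms in either case contribute at most

$$C\sum_\ell\int F_\ell\,|\ell|^{1/2}\langle\xi\rangle^2H'|\tilde{\mathbf g}'|\,U\,dz.$$

Lemma 7(ii) and $|\ell|\le|k|+|k'|$ give

$$|\ell|^{1/2}\langle\xi\rangle^2\lesssim T^5\langle z'\rangle^3(1+\Gamma^{1/2}).$$

Apply Cauchy–Schwarz in $\eta$ and Young's inequality in $k$. Since

$$\sum_k\|\langle z\rangle^3H\tilde{\mathbf g}(k,\cdot)\|_{L^2_\eta}\lesssim[\tilde g]_{d+3}\le1,$$

the reaction contribution is $\lesssim T^5F(\|U\|+D)$.

For $\mathcal Lu$, take $\ell=k$, so that $z'=(0,\xi)$. Lemma 7(i), (ii) give

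$$|k|^{1/2}A\lesssim T^{3/2}\Gamma^{1/2}L^nP\,\langle\xi\rangle^{n+2}e^{\Lambda(0,|\xi|)}.$$

By (H2), this term contributes $\lesssim T^{3/2}FD$.

For small $c_0$ we absorb the terms in $D$ and obtain $\frac d{dt}\|U\|^2\lesssim T^{-2}\|U\|^2+T^{12}F^2$. Gronwall's lemma gives

$$\|U(t)\|\lesssim\epsilon_u+T^6Y.\tag{12}$$

**Step 2: the density equation.** Integrate the equation for $u$ in time and evaluate at $z=(k,kt)$, $k\ne0$. This gives

$$\varrho(t,k)+1_{|k|\le R}\int_0^t|k|\,K_k\big(|k|(t-\tau)\big)\varrho(\tau,k)\,d\tau=\hat u(0,k,kt)+S^{\rm tr}+S^{\rm re}.\tag{13}$$

Here $S^{\rm tr}$ and $S^{\rm re}$ are the integrals over $\tau\in[0,t]$ of the transport and reaction terms. In them, $\xi=k(t-\tau)$ and $z'=(k-\ell,kt-\ell\tau)$, and $L,P$ are evaluated at $(\tau,\ell)$.

Let $B(t,k)=((1+t)|k|)^nP(t,k)$. Since $b(t)t\le b(\tau)\tau+(t-\tau)$, Lemma 5 gives

$$B(t,k)\le B(\tau,k)\,\big(1+|k|(t-\tau)\big)^ne^{\Lambda(0,|k|(t-\tau))}.$$

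By Lemma 8 and Young's inequality, $Y$ is bounded by a constant times the $Y$-norm of the right side of (13).

For $0\le\tau\le t$ we have $B(t,k)\lesssim\langle z\rangle^nH(\tau,z)$. Taking $\tau=0$ and using Lemma 7(v), the initial term has $Y$-norm $\lesssim\epsilon_u$.

**Step 3: transport.** At $z=(k,kt)$ we have $Q(\tau,z)=(1+\tau)^{-1/2}|\xi|$. Hence $|\xi|\le LJ(\tau,z)$. By Lemma 7(iii),

$$B(t,k)|\xi|\lesssim LA(\tau,z)\lesssim L^2PA(\tau,z').$$

Apply Minkowski's inequality in $(\tau,\ell)$, then Lemma 7(v), (11) and (12):

$$\|S^{\rm tr}\|_Y\lesssim\int_0^{t_*}\sum_\ell L^2P|\hat E[g]|\,\|U(\tau)\|\,d\tau\lesssim\beta\int_0^{t_*}\frac{\|U(\tau)\|}{(1+\tau)^9}\,d\tau\lesssim\beta(\epsilon_u+Y).$$

**Step 4: reaction.** Let $r$ and $\Delta$ be as in Lemma 6. By (5) and (6),

$$r=N(t,z)\le N(\tau,z)\le\nu(N(\tau,z'))+b(\tau)\tau|\ell|.$$

Subadditivity gives

$$P(t,k)=e^{-\Delta}e^{\Lambda(\tau,r)}\le e^{-\Delta}P(\tau,\ell)H(\tau,z').$$

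For reaction terms we also have $((1+t)|k|)^n\lesssim L^n$. Combining these bounds with (11), Lemma 6 and $H'|\hat{\tilde g}'|\lesssim\beta\langle z'\rangle^{-d-11}$, we get

$$|k|^{1/2}B\,|S^{\rm re}|\lesssim\frac\beta\delta\sum_\ell\int_0^t|k|^{1/2}|\ell|^{1/2}\,\Xi\,F_\ell(\tau)\,d\tau,\qquad\Xi=\langle k-\ell\rangle^{-d-1}\langle kt-\ell\tau\rangle^{-2}.$$

We have $\sum_\ell\int|\ell|\,\Xi\,d\tau\lesssim1$ and $\sum_k\int|k|\,\Xi\,dt\lesssim1$. Cauchy–Schwarz with the first bound, followed by Fubini with the second, yields

$$\|S^{\rm re}\|_Y\lesssim c_0Y.\tag{14}$$

Altogether $Y\le C\epsilon_u+Cc_0Y$. Choose $c_0$ with $Cc_0\le\frac12$, and use (12). ∎

## 5. Proof of Theorem 1 and its corollaries

**Regularized solutions.** For $R<\infty$, (10) is an ordinary differential equation in the space of real elements of $X_\delta$. Indeed, the sum over $\ell$ is finite, $\varphi_R$ and its derivatives are bounded, point evaluation of $\hat g$ is continuous, and translations in $z$ are bounded and strongly continuous. So there is a local $C^1$ solution. It continues as long as the finitely many modes of $E[g]$ stay bounded, because the right side then grows at most linearly in $\|g\|_{X_\delta}$.

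Suppose that $[g]_{d+11}\le\beta$ on $[0,t_*]$ and that $\epsilon\le1$. Apply Case A, where $n=m+d+8$. It gives $Y\lesssim\epsilon$ and $[g]_{m+1}\le\|U\|\lesssim T^6$. We have

$$\langle z\rangle^m\langle\xi\rangle H\lesssim L^{m+1}P\langle z'\rangle^{m+1}H'.$$

Hence (10), (H2) and (11) give

$$\|\langle z\rangle^mH\partial_t\mathbf g\|\lesssim\big(1+[g]_{m+1}\big)\sum_\ell L^{m+1}P|\hat E[g]|\lesssim T^6\sum_\ell L^{-d-6}F_\ell\lesssim T^{-1}F.\tag{15}$$

Since $H$ is nonincreasing in time and $\int T^{-1}F\,dt\le Y$, we obtain

$$[g(t)]_m\le C\epsilon.\tag{16}$$

Choose $c_*\le1$ with $Cc_*\le c_0/2$. As $m\ge d+12$, a continuity argument shows that the solution is global and that (16) holds for all $t$.

Now repeat (15) without the weights $H$ and $P$, and use $P\ge e^{\lambda't^s}$. This gives $\|\langle z\rangle^m\partial_t\mathbf g\|\lesssim T^{-1}e^{-\lambda't^s}F$. Therefore

$$\|\langle z\rangle^m(\mathbf g(t_2)-\mathbf g(t_1))\|\lesssim\epsilon(1+t_1)^{-1/2}e^{-\lambda't_1^s}\qquad(t_2\ge t_1).\tag{17}$$

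**The limit $R\to\infty$.** By (16), the functions $\hat g^R$ are $O(\langle z\rangle^{-m})$ and uniformly Hölder in $\eta$. By (10), they are locally Lipschitz in $t$, uniformly in $R$. So a subsequence converges locally uniformly.

The sum over $\ell$ is locally dominated by $C|\ell|^{1-m}$, so the limit solves (10) with $R=\infty$. Bounds (16) and (17) pass to the limit by weak lower semicontinuity. The solution is classical by Sobolev embedding.

Estimate (2) follows from (16) and Lemma 7(i), (v). The first part of (3) follows from (17). The second follows from (16) and $N(t,0,\eta)\ge(1-\theta)|\eta|$. Estimate (4) is Case B of Proposition 9.

**Uniqueness.** The uniqueness class consists of the solutions for which $[g(t)]_{d+12}$ is locally bounded in $t$.

Let $\tilde g$ be such a solution with the same data. By (10), $\tilde{\mathbf g}$ is continuous in $L^2$. The extra power of $\langle z\rangle$ controls the tails, so $[\tilde g(t)]_{d+11}$ is continuous. As long as this quantity is at most $\beta$, Case B gives $\tilde g=g$, and then it is at most $\beta/2$. Hence $\tilde g=g$ for all times. ∎

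**Proof of Corollary 2.** Take $w(q)=\min(1,q^{-1-\gamma})$. Then

$$\Phi(r)\le\int_0^\infty\log_+(rq^{-1/s})\,dq=r^s/s.$$

For (a), take $\lambda=0$ and choose $\delta_1$ with $8\delta_1^s/s\le\lambda_0$. Then set $\delta=\epsilon/c_*$ and $C_1=8c_*^{-s}/s$.

For (b), take $\lambda\in(\lambda',\lambda_0)$ and $\theta$ small. Choose $\delta_1$ with $\lambda+8\delta_1^s/s\le\lambda_0$, and set $\delta=\delta_0$. ∎

**Proof of Corollary 3.** Bounds (16) and (17) are uniform in $\varepsilon$, and $\hat W_\varepsilon\to\hat W_0$ pointwise. The compactness argument above and uniqueness give $\hat g^\varepsilon\to\hat g^0$ locally uniformly. By (16), the convergence holds in $H^{m-1}$, uniformly on bounded time intervals. By (17), it is uniform on $[0,\infty)$. ∎

## 6. Proof of Theorem 4

Take $\delta=\delta_0$, and choose $\epsilon_0$ so that $g^0=\epsilon h_{-1,0}$ satisfies $\|g^0\|_{X_\delta}\le c_*\delta/2$. For $t\ge0$ we have $\hat g^0(\pm e_1,\pm te_1)=\epsilon\phi(-t)=0$. Thus $g^0$ is a time-independent solution of (10), and $\rho^0=0$.

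**Linearization.** For small $a$, let $g^a$ be the solution from Theorem 1 and put $u=g^a-g^0$. Then

$$\partial_tu=\mathcal Lu+\mathcal B(u,g^0)+\mathcal B(u,u).$$

Case B and (16) give, with constants that may depend on $j_0$ and $r_0$,

$$\|\hat\rho^a\|_Y\lesssim a,\qquad|\hat u(t,z)|\lesssim\min(aT^6,\langle z\rangle^{-m}).$$

By Cauchy–Schwarz and dominated convergence, the contribution of $\mathcal B(u,u)$ to (13) is $o(a)$ for each $k$, locally uniformly in $t$.

Along a subsequence realizing the lower limit, $\hat\rho^a/a$ converges weakly for the $Y$-norm to some $\varrho$. The term coming from $\mathcal B(u,g^0)$ is a bounded linear function of the density, by (14). So $\varrho$ solves the linearized form of (13).

For $j\ge1$ write $W_j=\hat W(je_1)$, $K_j=K_{je_1}$ and $\varrho_j(r)=\varrho(r/j,je_1)$. The background couples mode $j$ only to modes $j\pm1$. The coupling to $j-1$ vanishes, because $\phi((j-1)\tau-jt)=0$ for $\tau\le t$.

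In the coupling to $j+1$, put $r=jt$ and $y=(j+1)\tau$. Then $j(t-\tau)=(r-y)+y/(j+1)$, and we obtain

$$\varrho_j+K_j*\varrho_j=1_{j=j_0}\,\phi(\cdot-r_0)-\frac{\epsilon W_{j+1}}{j+1}\Big[(j+1)(r\phi)*\varrho_{j+1}+\phi*(r\varrho_{j+1})\Big].\tag{18}$$

The modes $j>j_0$ solve a closed homogeneous system. Steps 2 and 4 of Proposition 9 bound their $Y$-norm by half of itself, so they vanish. By downward induction and causality, each remaining $\varrho_j$ is supported in $[r_0,\infty)$.

**An exact recursion.** Put $Z_j=\phi^{*j}*\varrho_j\in L^2$, where $\phi^{*j}$ is the $j$-fold convolution power. Multiplication by $r$ is a derivation for convolution. Convolving (18) with $\phi^{*j}$ therefore gives

$$Z_{j_0}+K_{j_0}*Z_{j_0}=\phi^{*(j_0+1)}(\cdot-r_0),$$

$$Z_j+K_j*Z_j=-\frac{\epsilon W_{j+1}}{j+1}\,r\,Z_{j+1}\qquad(1\le j<j_0).$$

Let $c=(1+\sup_j\|K_j\|_{L^1})^{-1}$. The function $\phi^{*(j_0+1)}$ has integral 1 and support in $[0,j_0+1]$, so its $L^2$ norm is at least $(j_0+1)^{-1/2}$. Since $r\ge r_0$ on the support of $Z_{j+1}$,

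$$\|Z_{j_0}\|_{L^2}\ge\frac c{\sqrt{j_0+1}},\qquad\|Z_j\|_{L^2}\ge\frac{c\,\epsilon r_0|W_{j+1}|}{j+1}\,\|Z_{j+1}\|_{L^2}.$$

Also $\|\varrho_1\|_{L^2}\ge\|Z_1\|_{L^2}$. Weak lower semicontinuity proves the first assertion.

For the second, let $y=cc_1\epsilon r_0$. Let $j_0$ be the largest positive integer with $yw(j_0)\ge j_0$, or $j_0=1$ if there is none. The logarithm of the product is at least

$$\sum_{j\ge2}\log_+\frac{yw(j)}j\ \ge\ \int_2^\infty\log_+\frac{yw(q)}q\,dq\ \ge\ \Phi(y)-2\log_+y-1.$$

Since $j_0\le\max(1,y)$, the second assertion follows. ∎

For $w=\min(1,q^{-1-\gamma})$ and $y\ge1$, one computes $\Phi(y)=(2+\gamma)y^{1/(2+\gamma)}-(1+\gamma)$. The perturbation $h_{j_0,r_0}$ has frequencies $|z|\lesssim r_0$. Letting $r_0\to\infty$ gives the optimality statements made after Theorem 4.
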